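\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\p}{\partial}
\newcommand{\n}[1]{\left\|#1\right\|}
\newcommand{\kk}{\langle k\rangle}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title{On the Flux Coupling of Two Conservation Laws in the Plane:\\
Global Solutions for Large Data}
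\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two scalar conservation laws in two space dimensions are coupled through their fluxes into a $2\times2$ system of Temple class, in which each characteristic velocity depends on both unknowns. We assume that the two laws are nondegenerate and mutually transversal on a given range of states, of any size, and that the coupling is weak. We prove that every measurable datum in that range yields a global entropy solution, which is a strong limit of viscous approximations. Moreover, the set of all entropy solutions is strongly precompact and periodic solutions decay to their mean. No bound on the total variation is used.

\medskip
\noindent\textbf{MSC 2020:} 35L65; 35L45; 35B25; 35B40.
\end{abstract}

\section{Introduction}

A scalar conservation law is well posed in any space dimension~\cite{Kruzkov}. It is natural to ask how much of this theory survives when two such laws are coupled. Colombo, Garavello and Tandy~\cite{CGT} prove that two Lipschitz processes can be coupled as soon as each depends in a Lipschitz way on the state of the other. For conservation laws, this covers couplings through integrals of the unknowns. A local coupling through the fluxes costs a derivative and, as noted in~\cite[\S~3.5]{CGT}, general $2\times2$ systems lie outside that framework.

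In one space dimension this gap is filled by $BV$ estimates~\cite{BressanBook} and by compensated compactness~\cite{DiPerna}. In two or more dimensions there is no comparable theory, see the survey~\cite{Chen}. Rauch~\cite{Rauch} showed that a $BV$ estimate forces the Jacobians of the fluxes to commute. For systems with commuting Jacobians, Dafermos~\cite{Dafermos} obtained $L^p$ estimates, and Frid and LeFloch~\cite{FridLeFloch} proved uniqueness in a class of regular $BV$ solutions. The existence results known to us rely on a decoupling. In the Keyfitz--Kranzer system one equation is scalar and is solved first~\cite{ABD,AD}; even there, existence and $BV$ bounds may fail~\cite{BressanIll,DeLellis}. In the multibranch systems of~\cite{BrenierCorrias}, each characteristic velocity depends only on its own Riemann invariant. Convex integration produces admissible solutions of the Euler equations~\cite{DLS}, but gives no information on viscous approximations.

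Here we construct global solutions for a class of systems in the plane with no such decoupling. A sample is
\begin{equation}\label{eq:model}
\left\{\begin{array}{l}
\displaystyle \p_t u_1+\dv\frac{f_1(r_1)+\eps\, r_1 f_2(r_2)}{1-\eps^2r_1r_2}=0\\[10pt]
\displaystyle \p_t u_2+\dv\frac{f_2(r_2)+\eps\, r_2 f_1(r_1)}{1-\eps^2r_1r_2}=0
\end{array}\right.
\qquad\mbox{where}\quad r_1=\frac{u_1}{1+\eps u_2},\quad r_2=\frac{u_2}{1+\eps u_1},
\end{equation}
with $x\in\R^2$ and $f_1,f_2\colon\R\to\R^2$. For $\eps=0$ these are two independent scalar laws. The whole class consists of the systems of Temple type~\cite{Temple}, with commuting Jacobians, that are close to such a pair. Theorem~\ref{thm:exist} solves the Cauchy problem globally for measurable data of large amplitude. To our knowledge, it is the first proof of the strong compactness of viscous approximations, for general bounded data, for a multidimensional system whose two characteristic fields act on each other.

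The starting point is a kinetic formulation, as in~\cite{LPT} for scalar laws and in~\cite{JPP,PT} for one dimensional systems. The kinetic velocity of each field contains a drift due to the other field. Averaging lemmas~\cite{GLPS,PS} are available for rough drifts~\cite{EKM,Panov}, provided the drift is a fixed function. In our case it oscillates with the solution. Nor does a small $\eps$ make it a perturbation. Indeed, oscillations of amplitude $\delta$ create a drift of size $\eps\delta$, while in the plane there is always a direction in which their dispersion is only of size $\delta^2$.

We turn this degeneracy to our advantage. Each field can oscillate, to leading order, only across one family of planes in space-time. Its drift is then nearly a shear, which a bi-Lipschitz change of variables removes. In the new variables the other field is seen to be still closer to a laminate. After finitely many exchanges of this kind, the drift is of size $\eps\delta^2$ and an averaging lemma applies.

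We do not prove uniqueness. Strong couplings, more than two equations and three space dimensions also remain open.

\medskip

Section~\ref{sec:main} defines the class of systems and states the main theorems. Section~\ref{sec:rigid} presents the rigidity result on which they rest, together with its three steps. Section~\ref{sec:appl} contains an example and the long time behavior. The proofs of the results in Sections~\ref{sec:main} and~\ref{sec:rigid} are in Section~\ref{sec:tech}, and the Appendix lists the classical tools they use.

\section{Definitions and Main Results}\label{sec:main}

Throughout, $\{i,j\}=\{1,2\}$. We write $\Div$ for the divergence in $(t,x)\in\R^3$ and $\wedge$ for the determinant of two vectors in $\R^2$. Fix compact intervals $I_1,I_2$ and fluxes $f_1,f_2\in C^\infty(\R;\R^2)$ satisfying:
\begin{description}
\item[(H1)] $f_i''(r_i)\wedge f_i'''(r_i)\neq0$ for $i=1,2$ and all $r_i\in I_i$.
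\item[(H2)] $\left(f_1'(r_1)-f_2'(r_2)\right)\wedge f_i''(r_i)\neq0$ for $i=1,2$ and all $(r_1,r_2)\in I_1\times I_2$.
\end{description}
In words, the two curves of velocities $f_i'(I_i)$ have nonzero curvature, and no tangent line to one of them meets the other.

The coupling is given by two functions $a_1,a_2\in C^\infty(\R;\R)$, and its strength is
\[
\eps=\n{a_1}_{C^4(\R)}+\n{a_2}_{C^4(\R)} .
\]
For $u=(u_1,u_2)$, define $r_i=r_i(u)\in\R$ and $F_i=F_i(u)\in\R^2$ by
\begin{equation}\label{eq:def}
u_i=r_i+a_i(r_i)\,u_j,\qquad F_i=f_i(r_i)+a_i(r_i)\,F_j .
\end{equation}
If $\eps$ is small, as we always assume, these are smooth functions on a fixed ball containing $I_1\times I_2$ in its interior. The set $\D=\{u\colon r_1\in I_1,\ r_2\in I_2\}$ is then a convex quadrilateral, at distance $O(\eps)$ from $I_1\times I_2$. We study the Cauchy problem
\begin{equation}\label{eq:CP}
\p_tu_i+\dv F_i(u)=0\quad(i=1,2),\qquad u(0,x)=u_o(x),\qquad x\in\R^2 .
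\end{equation}

\begin{remark}\rm
Smooth solutions satisfy $\p_tr_i+V_i\cdot\nabla r_i=0$, where
\[
V_i=\frac{f_i'(r_i)+a_i'(r_i)F_j}{1+a_i'(r_i)u_j},\qquad
\frac{\p V_i}{\p r_j}=a_i'(r_i)\left(1+O(\eps)\right)(V_j-V_i).
\]
Thus the Jacobians commute. Since $V_1\ne V_2$ by \textbf{(H2)}, the velocity $V_i$ does depend on $r_j$ wherever $a_i'\neq0$. Conversely, suppose that a $2\times2$ system has two Riemann invariants, common to all space directions, whose level sets are the straight lines $u_i=\xi+a_i(\xi)u_j$. Then $F_i-a_i(\xi)F_j$ is constant along each such line, so the system has the form~\eqref{eq:def}.
\end{remark}

Set $A_i=(u_i,F_i)\in\R^3$ and $\gamma_i(\xi)=(\xi,f_i(\xi))$. For $\xi\in\R$, let
\[
H_i^\xi=A_i-a_i(\xi)A_j-\gamma_i(\xi),\qquad K_i^\xi=\sign(r_i-\xi)\,H_i^\xi .
\]
By~\eqref{eq:def}, $H_i^\xi$ vanishes where $r_i=\xi$. Its time component $\eta_i^\xi$ is affine in $u$ and equals $(1+O(\eps))(r_i-\xi)$. Hence $K_i^\xi$ is a convex entropy--flux pair, which reduces to that of Kru\v zkov for $\eps=0$.

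\begin{definition}
A map $u\in L^\infty(\R_+\times\R^2;\D)$ is an \emph{entropy solution} to~\eqref{eq:CP} if, for $i=1,2$, all $\xi\in I_i$ and all nonnegative $\varphi\in C_c^\infty(\R^3)$,
\begin{align*}
\int_0^{\infty}\!\!\int_{\R^2}A_i(u)\cdot\nabla_{t,x}\varphi\,dx\,dt+\int_{\R^2}u_{o,i}\,\varphi(0,x)\,dx&=0,\\
\int_0^{\infty}\!\!\int_{\R^2}K_i^\xi(u)\cdot\nabla_{t,x}\varphi\,dx\,dt+\int_{\R^2}|\eta_i^\xi(u_o)|\,\varphi(0,x)\,dx&\ge0 .
\end{align*}
\end{definition}

\begin{theorem}\label{thm:exist}
Assume \textbf{\emph{(H1)--(H2)}}. There is $\eps_*>0$, depending only on $f_1,f_2,I_1,I_2$, such that the following holds for $\eps\le\eps_*$. For every $u_o\in L^\infty(\R^2;\D)$ and every $\sigma>0$, the problem
\begin{equation}\label{eq:visc}
\p_tu_i^\sigma+\dv F_i(u^\sigma)=\sigma\,\Delta u_i^\sigma\quad(i=1,2),\qquad u^\sigma(0,x)=u_o(x)
\end{equation}
has a global solution with values in $\D$. Every sequence $\sigma_n\to0$ has a subsequence along which $u^{\sigma_n}$ converges in $L^1_{\loc}([0,+\infty[\times\R^2)$ to an entropy solution to~\eqref{eq:CP}.
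\end{theorem}

This follows from a compactness theorem that does not depend on the type of approximation. Call $\mathcal P\subset C^0(\D;\R^3)$ the linear span of the constants, of $A_1$ and $A_2$, and of the fields $\int_{I_i}m(\xi)K_i^\xi\,d\xi$ with $m\in C^0(I_i)$ and $i=1,2$.

\begin{theorem}\label{thm:comp}
Assume \textbf{\emph{(H1)--(H2)}} and $\eps\le\eps_*$. Let $\Omega\subseteq\R^3$ be open and let $u^n\colon\Omega\to\D$ be measurable. If the sequence $\Div P(u^n)$ is precompact in $H^{-1}_{\loc}(\Omega)$ for every $P\in\mathcal P$, then $u^n$ is precompact in $L^1_{\loc}(\Omega)$.
\end{theorem}

\noindent Both theorems are proved in~\S~\ref{sub:main}.

\section{The Rigidity Result}\label{sec:rigid}

A blow-up argument reduces Theorem~\ref{thm:comp} to a statement on the torus $\R^3/\Z^3$. We call $y=(y_1,y_2,y_3)$ the variable on the torus, $\e_1,\e_2,\e_3$ the canonical basis and $v^{[k]}$ the $k$-th component of a vector $v$. On any torus, measures and norms $\n{\cdot}_p$ refer to the normalized Lebesgue measure.

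Let $M,C_o\geq1$. Consider smooth maps $\Gamma_i\colon[-M,M]\to\R^3$ and $\alpha_i\colon[-M,M]\to\R$ such that:
\begin{description}
\item[(N1)] $\Gamma_i(0)=0$, $\alpha_i(0)=0$, $\n{\Gamma_i}_{C^4}\le C_o$ and $\n{\alpha_i}_{C^4}\le C_o\,\eps\le 1/2$.
\item[(N2)] $\Gamma_i'(0)=\e_i$, $\ \Gamma_i''(0)^{[j]}=0$, $\ |\Gamma_i''(0)^{[3]}|\ge1/C_o$ and $|\Gamma_i'''(0)^{[j]}|\ge1/C_o$.
\end{description}
Given $\rho=(\rho_1,\rho_2)\in[-M,M]^2$, define the vectors $B_1,B_2$ and the kinetic velocities $X_1,X_2$ by
\begin{equation}\label{eq:BX}
B_i=\Gamma_i(\rho_i)+\alpha_i(\rho_i)B_j,\qquad X_i(\xi)=\Gamma_i'(\xi)+\alpha_i'(\xi)B_j .
\end{equation}
Thus $\rho_i$ is transported along $\e_i$. It disperses strongly along $\e_3$ and weakly along $\e_j$, and $\e_j$ is also the main direction of the drift $\alpha_i'B_j$.

A sequence of periodic vector fields $P_n$ is \emph{asymptotically solenoidal} if the mean of $P_n\cdot\nabla\varphi$ tends to $0$, uniformly over periodic $\varphi$ with $\n{\nabla\varphi}_2\le1$. The period lattice may depend on $n$. In Fourier variables, this means $\sum_{k\neq0}|k\cdot\widehat{P_n}(k)|^2/|k|^2\to0$.

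\begin{proposition}\label{prop:rigid}
There is $\eps_*>0$, depending only on $M$ and $C_o$, with the following property. Let $\eps\le\eps_*$ and let the measurable maps $\rho^n\colon\R^3/\Z^3\to[-M,M]^2$ satisfy, for $i=1,2$:
\begin{description}
\item[(S1)] For every $\psi\in C_c^\infty(\,]-M,M[\,\setminus\{0\})$, the sequence $\int_0^{\rho_i^n}\psi(\xi)X_i^n(\xi)\,d\xi$ is asymptotically solenoidal.
\item[(S2)] For every $t>0$ and both signs, $\limsup_n|\{\pm\rho_i^n\ge t\}|\le1/2$.
\end{description}
Then $\rho^n\to0$ in measure.
\end{proposition}

We omit the index $n$ and measure the oscillations by
\[
\delta=|\rho_1|+|\rho_2|,\qquad N=\sup_{t>0}\,t^5\,|\{\delta>t\}| .
\]
The proof is by contradiction. So in the rest of this section we assume \textbf{(S1)--(S2)} and that, along a subsequence, $N\to N_\infty>0$.

The constants implied by $\lesssim$ and $O(\cdot)$ depend only on $M$ and $C_o$. All estimates hold for $n$ large, and how large may depend on every other parameter. In particular, terms tending to $0$ can be bounded by $\sqrt N$.

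A \emph{level} is a dyadic number $L\le L_o$, where the dyadic number $L_o<1/4$ is small in terms of $C_o$ only. A \emph{profile of level $L$} is a smooth function $g$ with $g(0)=0$ and $|g'|+L|g''|\le1$, such that $g'$ is supported in $]L,4L[$ or in $]-4L,-L[$. The next property measures how close $g(\rho_i)$ is to a function of $y_j$ alone.

\begin{definition}
Property $\mathbf{(P}_z\mathbf{)}$ holds if, for $i=1,2$, every level $L$, every profile $g$ of level $L$ and every $\mu\in[L^{9/10},1]$, there is a function $Z$ with periodic gradient such that, with $R=g(\rho_i)-\p_jZ$,
\begin{align}
\n{R}_2+\mu\n{\p_3Z}_2&\lesssim\sqrt N\,\big(L^{-1/8}+\mu L^{-z}\big),\label{eq:Pa}\\
\n{\p_iZ}_2&\lesssim\sqrt N\,L^{-5/6},\label{eq:Pb}\\
\n{\p_1Z}_p+\n{\p_2Z}_p&\lesssim N^{1/p}L^{1-5/p}\qquad\quad\ \mbox{for }3\le p\le 100/19,\label{eq:Pc}\\
\n{\nabla Z}_p&\lesssim N^{1/p}L^{1/10-5/p}\qquad\mbox{for }3\le p\le100 .\label{eq:Pd}
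\end{align}
\end{definition}

We next describe the changes of variables $y\mapsto y-W(y)$. We do so for $i=1$; the case $i=2$ is obtained by exchanging the indices $1$ and $2$. Fix a level $\Lambda$ and a Lipschitz map $W\colon\R^3\to\R^3$ with periodic gradient, $W^{[1]}=0$ and $|\nabla W|\le1/4$. Set $E=\{\delta>\Lambda\}$ and define the residual drift and its majorants by
\[
\omega(\xi)=X_1(\xi)-\big(X_1(\xi)\cdot\nabla\big)W-\Gamma_1'(\xi),\qquad
\bar\omega_k=\one_E\sup_{\Lambda\le|\xi|\le4\Lambda}\big(|\omega^{[k]}|+\Lambda|\p_\xi\omega^{[k]}|\big).
\]

\begin{definition}
Property $\mathbf{(W}_s\mathbf{)}$ holds if, for $i=1$ and every level $\Lambda$, there is such a map $W$ with
\begin{gather}
\n{\bar\omega_1}_2+\n{\bar\omega_2}_2+\Lambda\|\p_3W^{[2]}\|_2\lesssim\eps\sqrt N\,\Lambda^{-s},\label{eq:Wa}\\
\n{\bar\omega_3}_2+\Lambda\|\p_3W^{[3]}\|_2\lesssim\eps\sqrt N\,(1+\Lambda^{1-s}),\label{eq:Wb}\\
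\|\p_1W^{[2]}\|_{100/19}\lesssim N^{19/100},\qquad
\|\p_1W^{[3]}\|_p\lesssim N^{1/p},\qquad
\|\p_2W^{[3]}\|_q\lesssim N^{1/q}\label{eq:Wc}
\end{gather}
for $p\in[3,100]$ and $q\in[2,100]$, and if the symmetric statement holds for $i=2$.
\end{definition}

The two properties improve each other.

\begin{lemma}\label{lem:straight}
Property $\mathbf{(W}_{3/2}\mathbf{)}$ holds. If $\mathbf{(P}_z\mathbf{)}$ holds for some $z\in\{\frac68,\frac78,\dots,\frac{13}8\}$, then $\mathbf{(W}_s\mathbf{)}$ holds with
$s=z-\frac14+\max\{0,(1-z)(z-\frac34)\}$.
\end{lemma}

\begin{lemma}\label{lem:lamin}
If $\mathbf{(W}_s\mathbf{)}$ holds with $s\ge1/2$, then $\mathbf{(P}_z\mathbf{)}$ holds for every $z\in\left]s,\frac{13}{8}\right]$, with constants that also depend on $z-s$.
\end{lemma}

\begin{lemma}\label{lem:aver}
If $\mathbf{(W}_{1/2}\mathbf{)}$ holds then, for $i=1,2$, every level $\Lambda$ and every $\theta\in\,]0,1[$,
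\[
\Lambda^5\,|\{|\rho_i|\ge4\Lambda\}|\lesssim\big(\theta^{1/2}+\theta^{-2}\eps^2\big)N .
\]
\end{lemma}

\noindent These lemmas and Proposition~\ref{prop:rigid} are proved in~\S~\ref{sub:rigid}.

\section{An Example and the Long Time Behavior}\label{sec:appl}

\subsection{Two Burgers Equations}

Let $I_1=I_2=[-b,b]$, with any $b>0$, and take two planar Burgers fluxes in relative motion:
\[
f_1(r)=\big(r^2/2,\ r^3/3\big),\qquad f_2(r)=\big(r^2/2,\ c\,r+r^3/3\big).
\]
Then $f_i''\wedge f_i'''=2$, and the two determinants in \textbf{(H2)} are $c\pm(r_1-r_2)^2$. Hence \textbf{(H1)--(H2)} hold for $c>4b^2$. If $a_1=a_2$ is a small multiple of the identity near $[-b,b]$, then~\eqref{eq:def}--\eqref{eq:CP} is system~\eqref{eq:model}. So, for $\eps$ small, \eqref{eq:model} has a global entropy solution for every measurable datum with $|r_1|,|r_2|\le b$.

\subsection{Compactness and Decay}

\begin{corollary}
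Assume \textbf{\emph{(H1)--(H2)}} and $\eps\le\eps_*$.
\begin{enumerate}
\item The set of all entropy solutions, with all data in $L^\infty(\R^2;\D)$, is precompact in $L^1_{\loc}([0,+\infty[\times\R^2)$.
\item If $u_o$ is $\Z^2$-periodic with mean $\bar u$, then~\eqref{eq:CP} has a periodic entropy solution. Every such solution satisfies
$\operatorname*{ess\,lim}_{t\to+\infty}\int_{[0,1]^2}|u(t,x)-\bar u|\,dx=0$.
\end{enumerate}
\end{corollary}

\begin{proof}
For $m\ge0$, the distribution $\Div\int m\,K_i^\xi(u)\,d\xi$ is a nonpositive measure on $\{t>0\}$. Its local mass is bounded uniformly in $u$, since $\D$ is bounded. Then \textbf{(A4)} in the Appendix and Theorem~\ref{thm:comp} give the first claim.

Periodic data have periodic viscous approximations, so a periodic solution exists. For the decay we follow Chen and Frid~\cite{ChenFrid}. The entropy solutions $u(Tt,Tx)$ converge weakly to $\bar u$ as $T\to+\infty$, because the mean is conserved. By the first claim they converge strongly, so that
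$T^{-1}\int_T^{2T}\!\int_{[0,1]^2}|u-\bar u|\,dx\,dt\to0$. With $\xi_i=r_i(\bar u)$, the function $t\mapsto\sum_i\int_{[0,1]^2}|\eta_i^{\xi_i}(u)|\,dx$ is essentially nonincreasing and is comparable to $\int_{[0,1]^2}|u-\bar u|\,dx$. The conclusion follows.
\end{proof}

\section{Technical Details}\label{sec:tech}

\subsection{Proofs for Section~\ref{sec:main}}\label{sub:main}

\begin{proof}[Proof of Theorem~\ref{thm:comp}]
Pass to a subsequence generating a Young measure $\nu_y$, $y\in\Omega$. Let $y_o$ be a Lebesgue point of $y\mapsto\langle\nu_y,\phi\rangle$ for all $\phi\in C^0(\D)$. Almost every point is of this kind, so it suffices to show that $\nu=\nu_{y_o}$ is a Dirac mass.

\medskip\noindent\textbf{1. Normal form.}
Let $\bar r_i$ be a median of $r_i$ under $\nu$, so that $\nu(r_i>\bar r_i)$ and $\nu(r_i<\bar r_i)$ are at most $1/2$. A bar denotes evaluation at the state $(\bar r_1,\bar r_2)$. Let $M=1+|I_1|+|I_2|$ and set $\rho_i=r_i-\bar r_i$, $B_i=H_i^{\bar r_i}$ and, for $|\xi|\le M$,
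\begin{gather*}
c_i(\xi)=\frac{1-\bar a_1\bar a_2}{1-\bar a_j\,a_i(\bar r_i+\xi)},\qquad
\alpha_i(\xi)=\frac{a_i(\bar r_i+\xi)-\bar a_i}{1-\bar a_j\,a_i(\bar r_i+\xi)},\\
\Gamma_i(\xi)=c_i(\xi)\left[\gamma_i(\bar r_i+\xi)-\gamma_i(\bar r_i)+\big(a_i(\bar r_i+\xi)-\bar a_i\big)\bar A_j\right].
\end{gather*}
Then
\begin{equation}\label{eq:ident}
B_i-\alpha_i(\xi)B_j-\Gamma_i(\xi)=c_i(\xi)\,H_i^{\bar r_i+\xi}.
\end{equation}
Indeed, the coefficients of $A_i$ and of $A_j$ on the two sides agree, and the two sides are equal at the state $\bar r$. Taking $\xi=\rho_i$ gives the first relation in~\eqref{eq:BX}. The $\xi$-derivative of~\eqref{eq:ident} is $-X_i(\xi)$. Hence, for $\psi$ as in \textbf{(S1)}, an integration by parts yields
\[
\int_0^{\rho_i}\psi\,X_i\,d\xi=\int_0^{\rho_i}\psi'c_i\,H_i^{\bar r_i+\xi}\,d\xi
=\frac12\int_{-M}^M\psi'c_i\left(K_i^{\bar r_i+\xi}+\sign(\xi)\,H_i^{\bar r_i+\xi}\right)d\xi .
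\]
This field belongs to $\mathcal P$, since $K_i^\xi=\pm H_i^\xi$ on $\D$ for $\xi\notin I_i$.

In the $C^4$ norm we have $\alpha_i=O(\eps)$ and $\Gamma_i=\gamma_i(\bar r_i+\cdot)-\gamma_i(\bar r_i)+O(\eps)$. By \textbf{(H1)--(H2)}, for $\eps$ small the determinants
\[
\det(\Gamma_i',\Gamma_i'',\Gamma_i''')(0)\qquad\mbox{and}\qquad\det(\Gamma_1',\Gamma_2',\Gamma_i'')(0)
\]
are bounded away from $0$, uniformly in $\bar r$. Let $\e_i=\Gamma_i'(0)$, and let $\e_3$ be a unit vector common to the two planes $\operatorname{span}\{\Gamma_i'(0),\Gamma_i''(0)\}$. Since $\e_j$ does not lie in the $i$-th plane, these three vectors form a basis. We express both points and vectors in this basis, which leaves $\Div$ unchanged. Then \textbf{(N1)--(N2)} hold, with $C_o$ depending only on $f_1,f_2,I_1,I_2$.

\medskip\noindent\textbf{2. Blow-up.}
For $P\in\mathcal P$ put $\bar P(y)=\langle\nu_y,P\rangle$. By assumption, $\Div(P(u^n)-\bar P)\to0$ in $H^{-1}_{\loc}$. On the unit cube $Q$, $\bar P(y_o+h\,\cdot)$ tends in $L^2$ to the constant $\bar P(y_o)$ as $h\to0$. Since $C^0(\D)$ is separable, a diagonal argument gives maps $v^l=u^{n_l}(y_o+h_l\,\cdot)$ on $Q$ that generate the constant Young measure $\nu$ and satisfy $\Div P(v^l)\to0$ in $H^{-1}(Q)$ for all $P\in\mathcal P$.

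Extend $v^l$ periodically and put $P_l=P(v^l)-\bar P(y_o)$. For $\zeta\in C_c^\infty(Q)$ and a periodic $\varphi$ with zero mean and $\n{\nabla\varphi}_2\le1$,
\[
\int_QP_l\cdot\nabla\varphi=\int_QP_l\cdot\nabla(\zeta\varphi)-\int_Q\varphi\,P_l\cdot\nabla\zeta+\int_Q(1-\zeta)P_l\cdot\nabla\varphi .
\]
The first two terms on the right tend to $0$ uniformly in $\varphi$, the second by Rellich's theorem. The third is bounded by a constant times $\n{1-\zeta}_2$, which is arbitrarily small. Thus $\rho(v^l)$ satisfies \textbf{(S1)}. It satisfies \textbf{(S2)} by the choice of $\bar r$. Proposition~\ref{prop:rigid} shows that $\nu$ is concentrated at $\bar r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
The heat flow of $u_o$ stays in the convex set $\D$. By Duhamel's formula, \eqref{eq:visc} has a solution with values near $\D$, smooth for $t>0$, on a time interval whose length does not depend on $u_o$. Since $H_i^\xi$ vanishes where $\eta_i^\xi$ does, $\eta=\eta_i^\xi(u^\sigma)$ solves $\p_t\eta+\dv(b\,\eta)=\sigma\Delta\eta$ with a bounded smooth field $b$. By Kato's inequality, $\eta^+$ and $\eta^-$ are subsolutions of this equation.

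Test against $\exp(-\sqrt{1+|x|^2})$ and apply Gronwall's lemma. This shows that $\eta$ keeps its sign when $\xi$ is an endpoint of $I_i$. So $u^\sigma$ stays in $\D$, and it extends to all times. Moreover,
\begin{equation}\label{eq:kato}
\Div K_i^\xi(u^\sigma)\le\sigma\Delta|\eta_i^\xi(u^\sigma)|\qquad\mbox{for all }\xi\in I_i .
\end{equation}

The entropy $\sum_i\int_{I_i}|\eta_i^\xi|\,d\xi$ is smooth on $\D$, and its Hessian is $2\,\mathrm{Id}+O(\eps)$. Its balance law shows that $\sigma|\nabla u^\sigma|^2$ is bounded in $L^1_{\loc}$. Hence $\sigma\Delta\phi(u^\sigma)\to0$ in $H^{-1}_{\loc}$ for every Lipschitz function $\phi$.

By~\eqref{eq:visc} and~\eqref{eq:kato}, for each $P\in\mathcal P$ the distribution $\Div P(u^\sigma)$ is the sum of such a term and of a locally bounded family of measures. By \textbf{(A4)}, Theorem~\ref{thm:comp} applies on $\{t>0\}$. The strong convergence allows us to pass to the limit in the weak forms of~\eqref{eq:visc} and~\eqref{eq:kato}, initial terms included.
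\end{proof}

\subsection{Proofs for Section~\ref{sec:rigid}}\label{sub:rigid}

By symmetry we take $i=1$ and write $X=X_1$, $\Gamma=\Gamma_1$, $\alpha=\alpha_1$. With $E=\{\delta>\Lambda\}$, the definition of $N$ gives
\begin{equation}\label{eq:tails}
\n{\delta^m\one_E}_p\lesssim N^{1/p}\Lambda^{m-5/p}\quad\mbox{if }0\le mp<5,\qquad
\n{\delta}_p\lesssim N^{1/p}\quad\mbox{if }p>5 .
\end{equation}
Only finitely many pairs $(m,p)$ with $m>0$ are used below.

By \textbf{(N1)--(N2)}, the components $i$, $3$ and $j$ of $\Gamma_i(\xi)$ are $O(|\xi|)$, $O(|\xi|^2)$ and $O(|\xi|^3)$, respectively. So~\eqref{eq:BX} gives $B_i=O(\delta)$, then $B_i^{[j]},B_i^{[3]}=O(\delta^2)$, and finally
\begin{equation}\label{eq:B}
B_2^{[1]}=O(\delta^2),\qquad B_2^{[k]}=\Gamma_2^{[k]}(\rho_2)+O(\delta^3)\quad\mbox{for }k=2,3 .
\end{equation}
On $E$ and for $\Lambda\le|\xi|\le4\Lambda$, it follows that
\begin{equation}\label{eq:X}
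|X^{[1]}-1|+|X^{[2]}|\lesssim\delta,\qquad|X^{[3]}|\lesssim\Lambda+\eps\delta^2 .
\end{equation}
The corresponding components of $\Lambda\,\p_\xi X$ obey the same bounds.

\begin{proof}[Proof of Lemma~\ref{lem:straight}]
For any $W$ we have $\omega^{[1]}=\alpha'B_2^{[1]}$, so $\n{\bar\omega_1}_2\lesssim\eps\sqrt N\Lambda^{-1/2}$. For $W=0$ we also have $\bar\omega_2\lesssim\eps\delta\one_E$ and $\bar\omega_3\lesssim\eps\delta^2\one_E$. Then~\eqref{eq:tails} gives $\mathbf{(W}_{3/2}\mathbf{)}$.

Now assume $\mathbf{(P}_z\mathbf{)}$ and put $\ell=\Lambda^{11/4-z}$. The exponent lies in $[9/8,2]$. This and the definition of $s$ give
\begin{equation}\label{eq:ell}
s\ge\tfrac12,\qquad\ell^{9/10}\le\Lambda,\qquad
\ell\,\Lambda^{-5/2}+\Lambda\,\ell^{-z}+\ell^{-1/8}\lesssim\Lambda^{-s}.
\end{equation}

\medskip\noindent\textbf{1. Construction of $W$.}
Apply a dyadic partition of unity to $\Gamma_2'$ and integrate from $0$. This gives
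\[
\Gamma_2^{[2]}(\xi)=\sum_Lg_{L,2}(\xi)+O(\ell+|\xi|^3),\qquad
\Gamma_2^{[3]}(\xi)=\sum_LL\,g_{L,3}(\xi)+O(\ell^2+|\xi|^3).
\]
The sums run over the levels $L\ge\ell$, and each $g_{L,k}$ is a bounded linear combination of two profiles of level $L$. The part of $\Gamma_2$ coming from $|\xi|>L_o$ is included in $O(|\xi|^3)$.

Apply $\mathbf{(P}_z\mathbf{)}$ to $\rho_2$ with $\mu=\max\{\Lambda,L^{9/10}\}$. We obtain $g_{L,k}(\rho_2)=\p_1Z_{L,k}+R_{L,k}$. Set
\[
Y^{[1]}=0,\qquad Y^{[2]}=\alpha'(0)\sum_LZ_{L,2},\qquad Y^{[3]}=\alpha'(0)\sum_LL\,Z_{L,3}.
\]
By~\eqref{eq:Pa},
\[
\n{R_{L,k}}_2+\Lambda\n{\p_3Z_{L,k}}_2\lesssim\sqrt N\big(L^{-1/8}+\Lambda L^{-z}+L^{9/10-z}\big).
\]
We sum over $L$, using $z\neq9/10$ and~\eqref{eq:ell}:
\begin{equation}\label{eq:sums}
\sum_L\big(\n{R_{L,2}}_2+\Lambda\n{\p_3Z_{L,2}}_2\big)\lesssim\sqrt N\Lambda^{-s},\qquad
\sum_LL\big(\n{R_{L,3}}_2+\Lambda\n{\p_3Z_{L,3}}_2\big)\lesssim\sqrt N .
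\end{equation}
For the second sum, note that $\Lambda\sum_LL^{1-z}\lesssim1$, because $(11/4-z)(z-1)<1$.

Summing~\eqref{eq:Pb}--\eqref{eq:Pd} gives convergent geometric series. Hence, for $k=1,2$,
\begin{equation}\label{eq:Y}
\begin{gathered}
\n{\nabla Y}_{100}\lesssim\eps N^{1/100},\qquad\|\p_kY^{[2]}\|_{100/19}\lesssim\eps N^{19/100},\\
\|\p_kY^{[3]}\|_3\lesssim\eps N^{1/3},\qquad\|\p_3Y^{[3]}\|_5\lesssim\eps N^{1/5},\qquad\|\p_2Y^{[3]}\|_2\lesssim\eps\sqrt N .
\end{gathered}
\end{equation}
Let $W$ be the Lipschitz truncation of $Y$ given by \textbf{(A2)}. Then $|\nabla W|\le1/4$, and $\nabla W=\nabla Y$ outside a set $\mathcal B$ with $|\mathcal B|\lesssim\eps^{100}N$.

On $\mathcal B$, the functions $\nabla W$ and $\bar\omega_k$ are bounded. So $\mathcal B$ contributes $O(\eps N^{1/p})$ to their $L^p$ norms, for $p\le100$. Thus~\eqref{eq:Wc} follows from~\eqref{eq:Y} by interpolation, and the bounds on $\p_3W$ in~\eqref{eq:Wa}--\eqref{eq:Wb} follow from~\eqref{eq:sums}.

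\medskip\noindent\textbf{2. The residual drift.}
Outside $\mathcal B$, for $k=2,3$,
\begin{align*}
\omega^{[k]}={}&\big(\alpha'(0)B_2^{[k]}-\p_1Y^{[k]}\big)+\big(\alpha'(\xi)-\alpha'(0)\big)B_2^{[k]}\\
&-(X^{[1]}-1)\,\p_1Y^{[k]}-X^{[2]}\p_2Y^{[k]}-X^{[3]}\p_3Y^{[k]}.
\end{align*}
On $E\setminus\mathcal B$ we have $\Lambda<\delta$ and $|\nabla Y|\le1/4$. So~\eqref{eq:B}--\eqref{eq:X} give
\begin{align*}
\bar\omega_2&\lesssim\eps\sum_L|R_{L,2}|+\Lambda|\p_3Y^{[2]}|+\eps\ell+\eps\delta^2+\delta\big(|\p_1Y^{[2]}|+|\p_2Y^{[2]}|\big),\\
\bar\omega_3&\lesssim\eps\sum_LL|R_{L,3}|+\Lambda|\p_3Y^{[3]}|+\eps\ell^2+\eps\delta^3+\delta\big(|\p_1Y^{[3]}|+|\p_2Y^{[3]}|\big)+\delta^2|\p_3Y^{[3]}| .
\end{align*}
In both lines, the first two terms are controlled by~\eqref{eq:sums}. By~\eqref{eq:ell},
\[
\n{\ell\,\one_E}_2\lesssim\sqrt N\Lambda^{-s},\qquad\n{\ell^2\one_E}_2\lesssim\sqrt N\Lambda^{1-s}.
\]
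The last three terms in the bound for $\bar\omega_3$ have $L^2$ norm $O(\eps\sqrt N)$. This follows from H\"older's inequality, \eqref{eq:Y}, $\n{\delta}_6\lesssim N^{1/6}$ and $\n{\delta^2}_{10/3}\lesssim N^{3/10}$. So~\eqref{eq:Wb} holds.

As for $\bar\omega_2$, we have $\n{\delta^2\one_E}_2\lesssim\sqrt N\Lambda^{-1/2}$. For the last term, let $1/p+1/p'=1/2$. By~\eqref{eq:tails} and~\eqref{eq:Pc}, for $k=1,2$ and $p\in\{4,100/19\}$,
\[
\n{\delta\,\one_E\,\p_kZ_{L,2}}_2\le\n{\delta\,\one_E}_{p'}\n{\p_kZ_{L,2}}_p\lesssim\sqrt N\,\Lambda^{-1/2}\,(L/\Lambda)^{1-5/p}.
\]
Take $p=4$ for $L\ge\Lambda$ and $p=100/19$ for $L<\Lambda$. The sum over $L$ is then $O(\sqrt N\Lambda^{-1/2})$. Since $\alpha'(0)=O(\eps)$ and $s\ge1/2$, this proves~\eqref{eq:Wa}.
\end{proof}

The next two proofs take place in the variables $\Phi(y)=y-W(y)$. The map $\Phi$ is bi-Lipschitz and its gradient is periodic, so it maps $\R^3/\Z^3$ onto another flat torus. Its Jacobian
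\[
J=(1-\p_2W^{[2]})(1-\p_3W^{[3]})-\p_3W^{[2]}\,\p_2W^{[3]}
\]
is bounded above and below by absolute positive constants, so $L^p$ norms on the two tori are equivalent. We use the same symbol for a function and for its composition with $\Phi^{-1}$. Derivatives in the new variables are denoted by $\tilde\p_k$.

For any field $P$ and test function $\varphi$, the integral of $J^{-1}D\Phi\,P\cdot\tilde\nabla\varphi$ in the new variables equals that of $P\cdot\nabla\varphi$ in the old ones. Moreover $D\Phi\,X=\Gamma'+\omega$. Hence, by \textbf{(S1)}, for every fixed $\psi$, real or complex valued,
\begin{equation}\label{eq:new}
J^{-1}\int_0^{\rho_1}\psi(\xi)\big(\Gamma'(\xi)+\omega(\xi)\big)\,d\xi\quad\mbox{is asymptotically solenoidal in the new variables.}
\end{equation}
Fourier coefficients refer to the new variables, and $k$ ranges over the nonzero frequencies.

\begin{proof}[Proof of Lemma~\ref{lem:lamin}]
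Let $g$ be a profile of level $\Lambda$, let $\mu\in[\Lambda^{9/10},1]$ and take $W$ from $\mathbf{(W}_s\mathbf{)}$. Put
\[
\kk=\big(k_1^2+k_2^2+\mu^2k_3^2\big)^{1/2},\qquad\beta=\sqrt N\big(\Lambda^{-1/8}+\mu\Lambda^{-z}\big).
\]
By~\eqref{eq:Wa}--\eqref{eq:Wb}, and since $s\ge1/2$ and $\mu\geq\Lambda$,
\[
\mathcal E:=\n{\bar\omega_3}_2+\mu\big(\n{\bar\omega_1}_2+\n{\bar\omega_2}_2+\Lambda^2|E|^{1/2}\big)\lesssim\sqrt N\big(1+\mu\Lambda^{-s}\big).
\]
In particular, $\mathcal E\,|\ln\Lambda|\lesssim\beta$.

\medskip\noindent\textbf{1. A partial averaging estimate.}
We use the Fourier transform in the velocity variable, as in~\cite{BouchutDesvillettes}. Let $v=\Gamma'^{[3]}/\Gamma'^{[1]}$. If $L_o$ is small then, for $\Lambda\le|\xi|\le4\Lambda$, \textbf{(N2)} gives
\[
\Gamma'^{[1]}\ge1/2,\qquad|v|\lesssim\Lambda,\qquad1\lesssim|v'|\lesssim1,\qquad|v''|\lesssim1 .
\]
Let $\psi$ be smooth, with support in that of $g'$ and with $|\psi|+\Lambda|\psi'|\lesssim1$. For $\lambda\ge0$ set
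\[
U_\lambda=\frac1J\int_0^{\rho_1}\psi\,e^{\ii\lambda v}\,d\xi,\qquad
S_\lambda=\frac1J\int_0^{\rho_1}\psi\,e^{\ii\lambda v}\,\frac{\omega+\Gamma'^{[2]}\e_2}{\Gamma'^{[1]}}\,d\xi .
\]
Both vanish outside $E$. Let $m(\lambda)=\min\{\Lambda,1/\lambda\}$. An integration by parts in $\xi$ gives $|U_\lambda|\lesssim m(\lambda)\one_E$ and
\[
\|S_\lambda^{[3]}\|_2+\mu\|S_\lambda^{[1]}\|_2+\mu\|S_\lambda^{[2]}\|_2\lesssim m(\lambda)\,\mathcal E .
\]
Therefore
\begin{equation}\label{eq:S}
\big\|\mu\,k\cdot\widehat S_\lambda/\kk\big\|_{\ell^2}\lesssim m(\lambda)\,\mathcal E .
\end{equation}

Now use~\eqref{eq:new} with the test function $\psi e^{\ii\lambda v}/\Gamma'^{[1]}$:
\begin{equation}\label{eq:ode}
k_1\widehat U_\lambda-\ii k_3\,\p_\lambda\widehat U_\lambda+k\cdot\widehat S_\lambda=|k|\,d_\lambda(k).
\end{equation}
Here $\n{d_\lambda}_{\ell^2}$ is uniformly bounded and tends to $0$, for each $\lambda$, as $n\to\infty$. For $k_3\neq0$, integrate this ordinary differential equation in $\lambda$ up to $T=\Lambda^{-5/2}$. The integrating factor has modulus $1$, so
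\[
|k_3\widehat U_0|\le|k_3\widehat U_T|+\int_0^T\big(|k\cdot\widehat S_\lambda|+|k|\,|d_\lambda|\big)\,d\lambda .
\]
This is trivially true also for $k_3=0$. Multiply by $\mu/\kk$ and take the $\ell^2$ norm. By~\eqref{eq:S} and dominated convergence,
\begin{equation}\label{eq:k3}
\big\|\mu k_3\widehat U_0/\kk\big\|_{\ell^2}\lesssim|E|^{1/2}/T+\mathcal E\,|\ln\Lambda|+o(1)\lesssim\beta .
\end{equation}
At $\lambda=0$, the function $-\ii\,\p_\lambda U_\lambda$ is $\Lambda$ times the function $U_0$ associated with $\psi v/\Lambda$. This test function is also admissible. So~\eqref{eq:ode}, \eqref{eq:S} and~\eqref{eq:k3} give
\begin{equation}\label{eq:k1}
\big\|k_1\widehat U_0/\kk\big\|_{\ell^2}\lesssim\Lambda\beta/\mu\le\beta .
\end{equation}

\medskip\noindent\textbf{2. The potential.}
Take $\psi=g'$, so that $G:=U_0=g(\rho_1)/J$. In the new variables $\tilde y$, define
\[
Z=\widehat G(0)\,\tilde y_2-\sum_{k\neq0}\frac{\ii k_2}{\kk^2}\,\widehat G(k)\,e^{\ii k\cdot\tilde y},\qquad\tilde R=G-\tilde\p_2Z .
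\]
The nonzero Fourier modes of $\tilde R$, $\tilde\p_1Z$ and $\mu\tilde\p_3Z$ are those of $G$ multiplied by
\[
(k_1^2+\mu^2k_3^2)/\kk^2,\qquad k_1k_2/\kk^2,\qquad\mu k_3k_2/\kk^2,
\]
respectively, and these three functions have zero mean. By~\eqref{eq:k3}--\eqref{eq:k1} and $z\le13/8$,
\begin{equation}\label{eq:Z2}
\|\tilde R\|_2+\mu\|\tilde\p_3Z\|_2\lesssim\beta,\qquad\|\tilde\p_1Z\|_2\lesssim\Lambda\beta/\mu\lesssim\sqrt N\Lambda^{-5/8}.
\end{equation}
After a dilation of $\tilde y_3$, the multipliers above are second order Riesz transforms. Since $|G|\lesssim\Lambda\one_E$ and $\mu\ge\Lambda^{9/10}$, \textbf{(A1)} gives, for $2\le p\le100$,
\begin{equation}\label{eq:Zp}
\|\tilde\p_1Z\|_p+\|\tilde\p_2Z\|_p\lesssim N^{1/p}\Lambda^{1-5/p},\qquad\|\tilde\p_3Z\|_p\lesssim N^{1/p}\Lambda^{1/10-5/p}.
\end{equation}

\medskip\noindent\textbf{3. Back to the original variables.}
The gradient of $Z$ is $\Z^3$-periodic in $y$, and
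\begin{equation}\label{eq:chain}
\p_kZ=\tilde\p_kZ-\p_kW^{[2]}\,\tilde\p_2Z-\p_kW^{[3]}\,\tilde\p_3Z .
\end{equation}
Estimate~\eqref{eq:Pd} follows at once from~\eqref{eq:Zp}.

For~\eqref{eq:Pc}, only the last term of~\eqref{eq:chain} needs attention. Let $k=1,2$ and $1/p=1/q+1/100$. By~\eqref{eq:Wc} and~\eqref{eq:Zp},
\begin{equation}\label{eq:cross}
\|\p_kW^{[3]}\,\tilde\p_3Z\|_p\le\|\p_kW^{[3]}\|_q\,\|\tilde\p_3Z\|_{100}\lesssim N^{1/p}\Lambda^{1/20}.
\end{equation}
This holds for $3\le p\le100/19$, and also for $p=2$ if $k=2$. In the former range $1-5/p\le1/20$, which gives~\eqref{eq:Pc}.

Estimate~\eqref{eq:Pb} follows from~\eqref{eq:chain}, \eqref{eq:Z2} and
\[
\|\p_1W^{[2]}\|_{100/19}\|\tilde\p_2Z\|_{100/31}\lesssim\sqrt N\Lambda^{-11/20},\qquad
\|\p_1W^{[3]}\|_3\|\tilde\p_3Z\|_6\lesssim\sqrt N\Lambda^{1/10-5/6}.
\]

It remains to prove~\eqref{eq:Pa}. Since $g(\rho_1)=J(\tilde\p_2Z+\tilde R)$, the expression of $J$ and~\eqref{eq:chain} show that $R=g(\rho_1)-\p_2Z$ equals
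\[
J\tilde R-\big[(1-\p_2W^{[2]})\,\p_3W^{[3]}+\p_3W^{[2]}\,\p_2W^{[3]}\big]\tilde\p_2Z+\p_2W^{[3]}\,\tilde\p_3Z .
\]
Note that the term $\p_2W^{[2]}\,\tilde\p_2Z$ has cancelled. Using $|\tilde\p_2Z|\lesssim\Lambda+|\tilde R|$, we get
\begin{align*}
|R|&\lesssim|\tilde R|+\Lambda|\p_3W^{[3]}|+\Lambda|\p_2W^{[3]}|+|\p_2W^{[3]}\,\tilde\p_3Z|,\\
\mu|\p_3Z|&\lesssim\mu|\tilde\p_3Z|+|\tilde R|+\mu\Lambda|\p_3W^{[2]}| .
\end{align*}
Every term on the right has $L^2$ norm $O(\beta)$, by~\eqref{eq:Z2}, \eqref{eq:Wa}--\eqref{eq:Wc} and~\eqref{eq:cross}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:aver}]
We estimate $|\{\rho_1\ge4\Lambda\}|$; the other sign is treated in the same way. Take $W$ from $\mathbf{(W}_{1/2}\mathbf{)}$. We follow the classical splitting of~\cite{GLPS}. Set
\[
\kappa=\big|(k_1,\Lambda^2k_2,\Lambda k_3)\big|,\qquad\pi(\xi,k)=k\cdot\Gamma'(\xi).
\]
By \textbf{(N1)--(N2)}, the function $\tau\mapsto\pi(\Lambda\tau,k)/\kappa$ differs by $O(\Lambda)$, in $C^3([1,4])$, from a polynomial of degree at most $2$ whose coefficient vector has norm comparable to $1$. If $L_o$ is small, \textbf{(A3)} gives
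\begin{equation}\label{eq:sub}
\big|\{\xi\in[\Lambda,4\Lambda]\colon|\pi(\xi,k)|\le2\theta\kappa\}\big|\lesssim\Lambda\,\theta^{1/2}.
\end{equation}

Choose $\psi\in C_c^\infty(\,]\Lambda,4\Lambda[\,)$ with $0\le\psi\lesssim1/\Lambda$ and $\int\psi=1$. Choose a cutoff $\phi\in C_c^\infty(\,]-2,2[\,;[0,1])$ equal to $1$ on $[-1,1]$. Let
\[
\chi(\xi)=J^{-1}\one_{\{\rho_1>\xi\}},\qquad G=\int\psi\,\chi\,d\xi,\qquad
\psi_k=\frac{\psi}{\pi}\Big(1-\phi\Big(\frac{\pi}{\theta\kappa}\Big)\Big).
\]
Then
\begin{equation}\label{eq:split}
\widehat G(k)=\int\psi\,\phi\Big(\frac\pi{\theta\kappa}\Big)\widehat\chi\,d\xi-\int\psi_k\;k\cdot\widehat{\chi\omega}\,d\xi+\int\psi_k\;k\cdot\big(\chi(\Gamma'+\omega)\big)^{\wedge}\,d\xi .
\end{equation}

By~\eqref{eq:sub}, the Cauchy--Schwarz inequality and Plancherel's theorem, the squared $\ell^2$ norm of the first term is $O(\theta^{1/2}|E|)$.

Since $|\psi_k|\lesssim1/(\Lambda\theta\kappa)$, the squared $\ell^2$ norm of the second term is at most a constant times
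\[
\theta^{-2}\big(\n{\bar\omega_1}_2^2+\Lambda^{-4}\n{\bar\omega_2}_2^2+\Lambda^{-2}\n{\bar\omega_3}_2^2\big)\lesssim\theta^{-2}\eps^2N\Lambda^{-5}.
\]
Here we used~\eqref{eq:Wa}--\eqref{eq:Wb} with $s=1/2$.

The third term tends to $0$ in $\ell^2$. Indeed, for fixed $\theta$ and $\Lambda$, the functions $|k|\psi_k$ are bounded in $C^2$ uniformly in $k$. Expanding them in Fourier series in $\xi$, we can write $|k|\psi_k=\sum_{l\in\Z}b_l(k)\phi_l(\xi)$. The $\phi_l\in C_c^\infty(\,]\Lambda,4\Lambda[\,)$ are fixed and uniformly bounded, and $\sup_k|b_l(k)|=O(l^{-2})$ with a constant independent of $n$. Now apply~\eqref{eq:new} to each $\phi_l$ and use dominated convergence in $l$.

Altogether,
\[
\|G-\widehat G(0)\|_2^2\lesssim\big(\theta^{1/2}+\theta^{-2}\eps^2\big)N\Lambda^{-5}.
\]
By \textbf{(S2)}, $G$ vanishes on a set whose measure is bounded from below. Hence $|\widehat G(0)|\lesssim\|G-\widehat G(0)\|_2$, and $\n{G}_2^2$ satisfies the same bound. Since $G=1/J$ on $\{\rho_1\ge4\Lambda\}$, the lemma follows.
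\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
If the conclusion fails, then $N\to N_\infty>0$ along a subsequence. By Lemmas~\ref{lem:straight} and~\ref{lem:lamin}, $\mathbf{(P}_{13/8}\mathbf{)}$ holds. In Lemma~\ref{lem:straight} we have $s\le z-\frac14+\frac1{64}<z-\frac18$. So the two lemmas lead from $\mathbf{(P}_z\mathbf{)}$ to $\mathbf{(P}_{z-1/8}\mathbf{)}$. After seven such steps we reach $\mathbf{(P}_{3/4}\mathbf{)}$, which implies $\mathbf{(W}_{1/2}\mathbf{)}$. Hence Lemma~\ref{lem:aver} applies.

Let $t_o^5=N_\infty/2$. For $t\in[t_o,2M]$, let $\Lambda$ be the largest level with $8\Lambda\le t$. Then $t\lesssim\Lambda$ and
\[
\{\delta>t\}\subseteq\{|\rho_1|\ge4\Lambda\}\cup\{|\rho_2|\ge4\Lambda\}.
\]
Only finitely many levels occur in this way. Thus, for $n$ large,
\[
N\le\max\left\{N_\infty/2,\ C\big(\theta^{1/2}+\theta^{-2}\eps^2\big)N\right\},
\]
where $C$ depends only on $M$ and $C_o$. Choose first $\theta$ and then $\eps_*$ so that $C(\theta^{1/2}+\theta^{-2}\eps_*^2)\le1/2$. Letting $n\to\infty$ gives $N_\infty\le N_\infty/2$, a contradiction.
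\end{proof}

\appendix
\section{Appendix: Classical Tools}

\begin{description}
\item[(A1)] For $1<p<\infty$, the multipliers $k_lk_m/|k|^2$, set equal to $0$ at $k=0$, are bounded on $L^p$ of any flat torus. The bound does not depend on the lattice, and it is uniform for $p$ in compact subsets of $]1,\infty[$. This follows from the same fact on $\R^3$ by transference, see~\cite[Chapter~VII]{SteinWeiss}.

\item[(A2)] Let $Y\colon\R^3\to\R^3$ have a $\Z^3$-periodic gradient in $L^p$, with $1<p<\infty$, and let $Y^{[1]}=0$. Then there is a Lipschitz map $W$ with periodic gradient such that $W^{[1]}=0$, $|\nabla W|\le1/4$ and $|\{\nabla W\neq\nabla Y\}|\le C_p\n{\nabla Y}_p^p$.

This is the Lipschitz truncation of~\cite{AcerbiFusco}. If $\n{\nabla Y}_p$ is not small, take $W=0$. Otherwise the linear part of $Y$ is small and is kept. The periodic part is Lipschitz, with small constant, on the set where the maximal function of its gradient is small. One extends it from this set to the torus, component by component.

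\item[(A3)] If $\n{h}_{C^3([1,4])}\le C$ and $|h|+|h'|+|h''|\ge1/C$ on $[1,4]$, then $|\{|h|\le\theta\}|\le C'\theta^{1/2}$ for all $\theta>0$, where $C'$ depends only on $C$.

Indeed, $[1,4]$ splits into a bounded number of intervals on each of which one of $|h|$, $|h'|$, $|h''|$ is bounded from below. On each of them the estimate is elementary.

\item[(A4)] Murat's lemma~\cite{Murat}, in the form used in~\cite{DiPerna}. Let a sequence be bounded in $W^{-1,\infty}_{\loc}$. If it is the sum of a sequence precompact in $H^{-1}_{\loc}$ and of a locally bounded sequence of measures, then it is precompact in $H^{-1}_{\loc}$.
\end{description}

\end{document}
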